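\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\begin{document}
\allowdisplaybreaks
\title{$C^{*}$-algebras with the similarity property on $L^{p}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For $1<p<\infty$ with $p\neq2$, we prove that a $C^{*}$-algebra is nuclear if and only if each of its bounded representations on an $L^{p}$ space is similar to a contractive representation on a subspace of an $L^{p}$ space. Nuclearity is also equivalent to the innerness of all derivations into $B(L^{p})$. Thus the $L^{p}$ version of Kadison's similarity problem has a negative answer for every nonnuclear $C^{*}$-algebra. Two positive results hold for all $C^{*}$-algebras: a representation on $L^{p}$ becomes a representation on $L^{2}$ after a change of density, and a representation on $l^{p}$ is similar to a direct summand of an $l^{p}$ sum of finite dimensional $*$-representations.
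\end{abstract}
\maketitle

\section{Introduction}
A {\it representation} of a $C^{*}$-algebra $\A$ on a Banach space $\X$ is a bounded linear multiplicative map $\phi$ from $\A$ into the algebra $B(\X)$ of bounded operators on $\X$. It is {\it contractive} if $\|\phi\|\leq1$. It is {\it similar} to a representation $\psi$ on $\Z$ if $\psi(a)=S\phi(a)S^{-1}$ for some invertible operator $S\colon\X\to\Z$ and all $a\in\A$. A {\it $\phi$-derivation} is a bounded linear map $\delta\colon\A\to B(\X)$ satisfying
\[\delta(ab)=\delta(a)\phi(b)+\phi(a)\delta(b),\]
and $\delta$ is {\it inner} if $\delta(a)=T\phi(a)-\phi(a)T$ for some $T\in B(\X)$ and all $a\in\A$.

Suppose that $1<p<\infty$ and $p\neq2$. By a theorem of Gardella and Thiel \cite{GT}, only commutative $C^{*}$-algebras have isometric representations on $L^{p}$ spaces. Boedihardjo \cite{Bo} proved that the $C^{*}$-algebras with an isomorphic representation on some $l^{p}(J)$ are the residually finite dimensional ones. These results tell us which algebras act, and the next problem is to describe the actions. The basic examples come from $*$-representations acting diagonally on an $l^{p}$ sum of Hilbert spaces. They are contractive, and the underlying space is isometric to a subspace of an $L^{p}$ space. Is every representation of $\A$ on an $L^{p}$ space similar to a contractive representation on a subspace of an $L^{p}$ space? (In view of \cite{GT}, subspaces must be allowed.) For $p=2$, this is Kadison's similarity problem \cite{Kad}. Kirchberg \cite{Ki} showed that it is equivalent to the corresponding problem for derivations, and the recent preprint \cite{OAI} answers it affirmatively for every $C^{*}$-algebra.

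We prove that for each $p\neq2$, the answer is affirmative exactly when $\A$ is nuclear, and that the same is true for the derivation problem (Theorem \ref{main}). Connes \cite{Co2} and Haagerup \cite{Ha2} characterized nuclearity by the innerness of derivations into all dual bimodules. Our result shows that the bimodules $B(L^{p})$, for one value of $p\neq2$, are enough. On Hilbert space, the closest result is Pisier's characterization of nuclearity by the size of the similarity \cite{Pi}.

We also prove that every representation of every $C^{*}$-algebra on $L^{p}$ is $R$-bounded, and hence is bounded on $L^{2}$ after a change of density (Theorem \ref{density}). $R$-boundedness was known for commutative algebras, by de Pagter and Ricker \cite{PR} (see also \cite{KL}), and for nuclear algebras, by Ricard \cite[Theorem 5.1]{LM}. Those results hold on all spaces with property $(\alpha)$, whereas ours concerns $L^{p}$. Finally, we use the compactness theorem of \cite{Bo} to describe all representations on $l^{p}$ (Theorem \ref{small}). None of our proofs depends on \cite{OAI}.

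The counterexamples in Theorem \ref{main} are triangular representations built from a row and column decomposition, a device familiar from \cite{Pi,Pibook}. The idea of combining such a decomposition with random vectors whose small subfamilies are Bessel sequences comes from OpenAI's solution of Dixmier's problem for groups; see \cite{Dix} for an account. For $C^{*}$-algebras one has to control the whole unit ball, and the pieces of the decomposition do not commute. We handle this with independent copies and a normalization resembling that of Hayashi and Nagaoka \cite{HN}, and with random sign matrices from $l^{2}$ to $l^{p}$ near the critical size in \cite{BGN}. In Theorem \ref{density}, amenability is replaced by a long random word, in the spirit of Kaimanovich's double ergodicity theorem \cite{Kai}.

\section{Main results and proofs}
All spaces are complex and all subspaces are closed. We write $p'$ for the conjugate exponent of $p$, and $C$ for positive constants that depend only on $p$ and may change from line to line. Dual pairings are sesquilinear. If $\phi$ is a representation on $\X$, then $\phi^{\sharp}(a)=\phi(a^{*})^{*}$ is a representation on the dual space. A nonzero representation $\phi$ extends to a unital representation of the unitization, with norm at most $3\|\phi\|$. The symbol $\E$ applied to a function on a finite set denotes its average.

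\begin{theorem}\label{main}
Let $1<p<\infty$ and $p\neq2$. For a $C^{*}$-algebra $\A$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\A$ is nuclear.
\item Every representation of $\A$ on an $L^{p}$ space is similar to a contractive representation on a subspace of an $L^{p}$ space.
\item For every representation $\phi$ of $\A$ on an $L^{p}$ space, every $\phi$-derivation is inner.
\item For every representation of $\A$ on an $L^{p}$ space, every complemented invariant subspace has an invariant complement.
\end{enumerate}
If $\A$ is separable, it suffices to test (ii), (iii) or (iv) on $L^{p}[0,1]$.
\end{theorem}

\begin{theorem}\label{density}
Let $1<p<\infty$. Let $\mu$ be a $\sigma$-finite measure and let $\phi$ be a representation of a $C^{*}$-algebra $\A$ on $L^{p}(\mu)$. Then
\begin{enumerate}[(i)]
\item $\phi$ is $R$-bounded: for all contractions $a_{1},\ldots,a_{n}\in\A$ and all $x_{1},\ldots,x_{n}\in L^{p}(\mu)$,
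\[\Big\|\Big(\sum_{i}|\phi(a_{i})x_{i}|^{2}\Big)^{\frac12}\Big\|_{p}\leq C\|\phi\|^{3}\Big\|\Big(\sum_{i}|x_{i}|^{2}\Big)^{\frac12}\Big\|_{p};\]
\item there is a measurable function $v$ with values in $(0,\infty)$ such that, for all $a\in\A$ and $x\in L^{p}(\mu)$,
\[\int|\phi(a)x|^{2}v\,d\mu\leq C\|\phi\|^{6}\|a\|^{2}\int|x|^{2}v\,d\mu.\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{small}
Let $1<p<\infty$ and $p\neq2$. Let $\phi$ be a representation of a $C^{*}$-algebra $\A$ on $l^{p}=l^{p}(\mathbb{N})$. Then there are $*$-representations $\pi_{j}$ of $\A$ on finite dimensional Hilbert spaces $\Hi_{j}$ such that $\phi$ is similar to the restriction of $\oplus_{j}\pi_{j}$ to an invariant subspace of $(\oplus_{j}\Hi_{j})_{l^{p}}$ that has an invariant complement.
\end{theorem}

So the similarity problem on $l^{p}$ has an affirmative answer for all $C^{*}$-algebras, in contrast with the problem on $L^{p}[0,1]$. We do not know whether Theorem \ref{main} remains true if the contractive representation in (ii) is allowed to act on a quotient of a subspace of an $L^{p}$ space.

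The three theorems are proved after the lemmas below. Most of the work goes into showing that (ii) in Theorem \ref{main} fails when $\A$ is not nuclear. We first show that a contractive representation on a subspace of $L^{p}$ has an invariant inner product with values in $L^{p/2}$. It therefore inherits every $l^{p}$ matrix inequality satisfied by $*$-representations (Lemma \ref{matrix}). We then construct, for any noninjective von Neumann algebra, uniformly bounded representations that violate these inequalities by arbitrarily large factors (Lemma \ref{example}).

If $g_{1},g_{2},\ldots$ are independent complex Gaussian variables normalized in $L^{p}$, then for $x_{1},\ldots,x_{n}$ in an $L^{p}$ space,
\begin{equation}\label{gauss}
\Big\|\Big(\sum_{i}|x_{i}|^{2}\Big)^{\frac12}\Big\|_{p}^{p}=\E\Big\|\sum_{i}g_{i}x_{i}\Big\|_{p}^{p}.
\end{equation}
So applying one operator $T$ to all the $x_{i}$ multiplies this quantity by at most $\|T\|^{p}$, even if $T$ is defined only on a subspace. Gaussian variables also show that an $l^{p}$ sum of Hilbert spaces is isometric to a complemented subspace of an $L^{p}$ space, which can be taken to be $L^{p}[0,1]$ in the separable case.

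The first two lemmas are used in all three theorems. Lemma \ref{khin} is a dual form of the noncommutative Khintchine inequality of Lust-Piquard and Pisier \cite{LP}. We include the truncation proof of Haagerup and Musat \cite{HM}.

\begin{lemma}\label{khin}
Let $a_{1},\ldots,a_{n}$ be elements of a $C^{*}$-algebra $\A$ with $\sum_{k}\|a_{k}\|^{2}\leq1$. Then there is a function $b\colon\{-1,1\}^{n}\to\A$ such that $\|b(\epsilon)\|\leq4$ for all $\epsilon$ and $\E\,\epsilon_{k}b(\epsilon)=a_{k}$ for all $k$.
\end{lemma}
\begin{proof}
Taking real and imaginary parts, it suffices to obtain the bound $2$ when the $a_{k}$ are self-adjoint and $\sum_{k}a_{k}^{2}\leq1$. Let $s=\sum_{k}\epsilon_{k}a_{k}$. Then
\[\E s^{4}=\Big(\sum_{k}a_{k}^{2}\Big)^{2}+\sum_{k<l}(a_{k}a_{l}+a_{l}a_{k})^{2}\leq1+2\sum_{k\neq l}a_{k}a_{l}^{2}a_{k}\leq3.\]
Let $b_{0}=h(s)$, where $h(t)=\max(-1,\min(t,1))$. Since $|t-h(t)|\leq t^{2}/4$, Bessel's inequality shows that the elements $\tilde a_{k}=a_{k}-\E\,\epsilon_{k}b_{0}$ satisfy $\sum_{k}\tilde a_{k}^{2}\leq\E(s-b_{0})^{2}\leq\frac14$. Repeat the construction with $2\tilde a_{k}$ to obtain $b_{1}$, and so on. Then $b=\sum_{j\geq0}2^{-j}b_{j}$ works.
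\end{proof}

\begin{lemma}\label{square}
Let $1<p<\infty$. Let $\phi$ be a representation of $\A$ on a subspace $\Z$ of an $L^{p}$ space. For finite families in $\A$ and $\Z$ with $\sum_{k}\|a_{k}\|^{2}\leq1$, we have
\begin{align}
\Big\|\Big(\sum_{k,i}|\phi(a_{k})x_{i}|^{2}\Big)^{\frac12}\Big\|_{p}&\leq C\|\phi\|\Big\|\Big(\sum_{i}|x_{i}|^{2}\Big)^{\frac12}\Big\|_{p},\label{col}\\
\Big\|\sum_{k}\phi(a_{k})x_{k}\Big\|_{p}&\leq C\|\phi\|\Big\|\Big(\sum_{k}|x_{k}|^{2}\Big)^{\frac12}\Big\|_{p}.\label{row}
\end{align}
\end{lemma}
\begin{proof}
Take $b$ from Lemma \ref{khin}. Since $\sum_{k}\phi(a_{k})x_{k}=\E\,\phi(b(\epsilon))\sum_{k}\epsilon_{k}x_{k}$, Khintchine's inequality gives (\ref{row}). By duality, Khintchine's inequality also gives $(\sum_{k}|\E\,\epsilon_{k}h|^{2})^{p/2}\leq C\,\E|h|^{p}$ for scalar functions $h$ of $\epsilon$. Applying this pointwise to $h=\phi(b(\epsilon))x$ and integrating, we get (\ref{col}) for a single vector $x$. For the general case, put $x=\sum_{i}g_{i}x_{i}$, take $p$-th moments, and use (\ref{gauss}) and the equivalence of the moments of a Gaussian vector in a Hilbert space.
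\end{proof}

The next lemma is proved by a variant of the Alaoglu-Birkhoff ergodic argument \cite{AB}.

\begin{lemma}\label{form}
Let $1<p<\infty$ and $p\neq2$. Let $\psi$ be a unital contractive representation of a unital $C^{*}$-algebra $\A$ on a subspace $\Z$ of $L^{p}(\nu)$. Then there is a sesquilinear map $Q\colon\Z\times\Z\to L^{p/2}(\nu)$ such that for all $x,y\in\Z$ and $a\in\A$, we have $Q(x,x)\geq0$, $Q(\psi(a)x,y)=Q(x,\psi(a^{*})y)$ and
\begin{equation}\label{Qnorm}
C^{-1}\|x\|^{p}\leq\int Q(x,x)^{p/2}\,d\nu\leq C\|x\|^{p}.
\end{equation}
\end{lemma}
\begin{proof}
Let $q=p/2$. For nonnegative $F,G\in L^{q}(\nu)$, put
\[\Phi(F)=\int F^{q}\,d\nu,\qquad D(F,G)=\Big|\Phi(F)+\Phi(G)-2\Phi\Big(\frac{F+G}{2}\Big)\Big|.\]
Since $q\neq1$, the function $t^{q}$ is strictly convex or strictly concave. By homogeneity and compactness, for each $\gamma>0$ there is $c_{\gamma}$ such that
\[\int|F-G|^{q}\,d\nu\leq\gamma\,\Phi(F+G)+c_{\gamma}D(F,G).\]
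Hence $D(F,G)=0$ only when $F=G$, and a bounded sequence $(F_{n})$ converges in $L^{q}(\nu)$ if and only if $D(F_{n},F_{m})\to0$ as $n,m\to\infty$.

Let $\mathcal{C}$ be the cone of finite sums $\sum_{i}|x_{i}|^{2}$ with $x_{i}\in\Z$. For a unitary $u\in\A$, set
\[T_{u}\Big(\sum_{i}|x_{i}|^{2}\Big)=\sum_{i}|\psi(u)x_{i}|^{2}.\]
Since $\psi(u)$ is an isometry, (\ref{gauss}) shows that this operation preserves $\Phi$ and $D$. Therefore $T_{u}$ is well defined on $\mathcal{C}$. It extends to a continuous, additive and positively homogeneous map of the closure $\overline{\mathcal{C}}$ that preserves $\Phi$. These maps define an action of the unitary group.

For $F\in\mathcal{C}$, let $\mathcal{K}(F)$ be the closed convex hull of the orbit of $F$. It is bounded by (\ref{col}). Minimize $\Phi$ on $\mathcal{K}(F)$ if $q>1$, and maximize it if $q<1$. Every extremizing sequence satisfies $D(F_{n},F_{m})\to0$. So the extremum is attained at a unique point $PF$, which is fixed by all $T_{u}$. Clearly $PT_{u}=P$ and $P$ is positively homogeneous.

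We claim that $P$ is additive. For a fixed point $G\in\overline{\mathcal{C}}$ and for $F\in\overline{\mathcal{C}}$, let
\[\Lambda_{G}(F)=\int FG^{q-1}\,d\nu=\lim_{t\downarrow0}\frac{\Phi(G+tF)-\Phi(G)}{qt}\in[0,\infty],\]
where $0\cdot\infty=0$. The first formula shows that $\Lambda_{G}$ is additive and positively homogeneous, and the second that it is invariant. Moreover, $\Lambda_{G}(F_{1})=\Lambda_{G}(F)$ whenever $F\in\mathcal{C}$ and $F_{1}\in\mathcal{K}(F)$. For $q>1$, this follows from continuity. For $q<1$, Fatou's lemma gives $\Lambda_{G}(F_{1})\leq\Lambda_{G}(F)$. The reverse inequality holds because $\Phi(G+tF_{1})\geq\Phi(G+tF)$, by the invariance, concavity and continuity of $\Phi$.

Now let $G_{1}=P(F_{1}+F_{2})$ and $G_{2}=PF_{1}+PF_{2}$, where $F_{1},F_{2}\in\mathcal{C}$. Both are fixed points, and $\Lambda_{G}(G_{1})=\Lambda_{G}(G_{2})$ for every fixed point $G$. Take $G=G_{1}$ and $G=G_{2}$. All four integrals are then finite, so if $q<1$, the functions $G_{1}$ and $G_{2}$ have the same support. For either range of $q$, we obtain
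\[\int_{\{G_{1}+G_{2}>0\}}(G_{1}-G_{2})(G_{1}^{q-1}-G_{2}^{q-1})\,d\nu=0.\]
As $t^{q-1}$ is strictly monotone, $G_{1}=G_{2}$. This proves the claim.

Thus $P$ extends linearly to the span of $\mathcal{C}$, which contains $x\overline{y}$ for all $x,y\in\Z$. Let $Q(x,y)=P(x\overline{y})$. By polarization, $Q(\psi(u)x,\psi(u)y)=Q(x,y)$. The adjoint relation follows because the unitaries span $\A$. Finally, a convex combination of the orbit of $|x|^{2}$ has the form $\sum_{k}|\psi(a_{k})x|^{2}$ with $\sum_{k}\|a_{k}\|^{2}=1$ and $\sum_{k}a_{k}^{*}a_{k}=1$. So (\ref{col}) gives the upper bound in (\ref{Qnorm}), and (\ref{row}) applied to $x=\sum_{k}\psi(a_{k}^{*})\psi(a_{k})x$ gives the lower bound.
\end{proof}

Let $\A$ be unital and let $a$ be an $m\times n$ matrix over $\A$ with rows $a_{1},\ldots,a_{m}$. For a representation $\phi$ on $\X$, we write $\|\phi(a)\|_{p\to p}$ for the norm of the entrywise image $\phi(a)\colon l^{p}_{n}(\X)\to l^{p}_{m}(\X)$. Define
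\[\|a\|_{(p)}=\sup_{\pi}\|\pi(a)\|_{p\to p},\]
where $\pi$ runs over the $*$-representations of $\A$. By duality, $\|a^{*}\|_{(p')}=\|a\|_{(p)}$. By the GNS construction, $\|a\|_{(p)}$ is the least constant $c$ such that
\begin{equation}\label{states}
\sum_{i=1}^{m}\sigma(a_{i}^{*}a_{i})^{p/2}\leq c^{p}\sum_{k=1}^{n}\sigma(e_{kk})^{p/2}
\end{equation}
for all states $\sigma$ of $M_{n}(\A)$, where the $e_{kk}$ are the diagonal matrix units. If $\A\subset B(\Hi)$, then the vector states from $(\Hi\otimes l^{2})^{n}$ are weak$^{*}$ dense in the state space. So the representation on $\Hi\otimes l^{2}$ alone computes $\|a\|_{(p)}$.

\begin{lemma}\label{matrix}
If $\psi$ is as in Lemma \ref{form}, then $\|\psi(a)\|_{p\to p}\leq C\|a\|_{(p)}$ for every matrix $a$ over $\A$.
\end{lemma}
\begin{proof}
Fix $x_{1},\ldots,x_{n}\in\Z$ and let $y_{i}=\sum_{k}\psi(a_{ik})x_{k}$. The map
\[\Theta(b)=\sum_{k,l}Q(\psi(b_{kl})x_{l},x_{k})\]
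from $M_{n}(\A)$ to $L^{p/2}(\nu)$ is positive, with $\Theta(a_{i}^{*}a_{i})=Q(y_{i},y_{i})$ and $\Theta(e_{kk})=Q(x_{k},x_{k})$. Its values vanish off the support of $\Theta(1)$. On that support, $\Theta(\cdot)/\Theta(1)$ is a unital positive map into $L^{\infty}$, so its composition with any character of $L^{\infty}$ is a state. By (\ref{states}),
\[\sum_{i}Q(y_{i},y_{i})^{p/2}\leq\|a\|_{(p)}^{p}\sum_{k}Q(x_{k},x_{k})^{p/2}\]
almost everywhere. Integrate and use (\ref{Qnorm}).
\end{proof}

The next three lemmas prepare the construction in Lemma \ref{example}. From here through that lemma, $\M$ is a noninjective von Neumann algebra in standard form \cite{Ha1} on $\Hi$, with modular conjugation $J$. For $b\in B(\Hi)$, let $b'=JbJ$. The map $b\mapsto b'$ is a conjugate linear $*$-automorphism of $B(\Hi)$ that carries $\M$ onto its commutant.

\begin{lemma}\label{paradox}
For every $\eta>0$, there are contractions $u_{1},\ldots,u_{n}\in\M$, positive contractions $h_{1},\ldots,h_{n}\in B(\Hi)$ and a unit vector $\xi\in\Hi$ such that
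\[\frac1n\sum_{k}h_{k}\leq\eta,\qquad\frac1n\sum_{k}u_{k}(1-h_{k})u_{k}^{*}\leq\eta,\qquad\max_{k}\|u_{k}u_{k}'\xi-\xi\|\leq\eta.\]
\end{lemma}
\begin{proof}
If the semifinite summand of $\M$ is not injective, call it $\N_{0}$. Otherwise the type III summand is not injective. That summand is a crossed product $\N_{0}\rtimes\mathbb{R}$ with $\N_{0}$ semifinite \cite[Theorem XII.1.1]{Ta}. Crossed products by amenable groups preserve injectivity \cite{Co1}, so $\N_{0}$ is not injective. Averaging the dual action against an invariant mean gives a conditional expectation from the summand onto $\N_{0}$. In both cases, the finite projections of $\N_{0}$ increase to its unit, so $\N=e\N_{0}e$ is not injective for some finite projection $e\in\N_{0}$. We have a conditional expectation $E\colon e\M e\to\N$, which need not be normal.

By \cite[Lemma 2.2]{Ha3}, a finite von Neumann algebra is injective if $\|\sum_{k=1}^{l}zv_{k}\otimes\overline{zv_{k}}\|_{\min}=l$ for all finite families of unitaries $v_{k}$ and all nonzero central projections $z$. So after replacing $e$ by a central projection of $\N$, there are unitaries $v_{1},\ldots,v_{l}$ of $\N$ with $\|\frac1l\sum_{k}v_{k}\otimes\overline{v_{k}}\|_{\min}<1$. Let $u_{1},\ldots,u_{n}$ list, with multiplicity, their products of a sufficiently large fixed length. Then the map $X\mapsto\frac1n\sum_{k}u_{k}Xu_{k}^{*}$ has norm at most $\eta$ on the Hilbert-Schmidt operators on $e\Hi$.

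Let $\rho_{1},\rho_{2}$ be positive operators of trace one on $e\Hi$. The Powers-St{\o}rmer inequality $\|\rho_{1}^{1/2}-\rho_{2}^{1/2}\|_{2}^{2}\leq\|\rho_{1}-\rho_{2}\|_{1}$ \cite{PS}, applied to $\rho_{1}$ and $u_{k}^{*}\rho_{2}u_{k}$, gives
\begin{align*}
\min_{0\leq h\leq e}\big[\Tr(\rho_{1}h)+\Tr(\rho_{2}u_{k}(1-h)u_{k}^{*})\big]&=1-\tfrac12\|\rho_{1}-u_{k}^{*}\rho_{2}u_{k}\|_{1}\\
&\leq\Tr(u_{k}\rho_{1}^{1/2}u_{k}^{*}\rho_{2}^{1/2}).
\end{align*}
The average of the last expression over $k$ is at most $\eta$. The tuples $(h_{1},\ldots,h_{n})$ with $0\leq h_{k}\leq e$ form a weak$^{*}$ compact convex set. So the minimax theorem yields one tuple with
\[\Big\|\frac1n\sum_{k}h_{k}\Big\|+\Big\|\frac1n\sum_{k}u_{k}(1-h_{k})u_{k}^{*}\Big\|\leq\eta.\]

If $\tau$ is a tracial state of $\N$, then $\tau\circ E$ is a state of $e\M e$ invariant under conjugation by each $u_{k}$. It is a weak$^{*}$ limit of normal states. By Mazur's theorem, there is a normal state $\sigma$ of $\M$ with $\sigma(e)=1$ and $\|\sigma(u_{k}^{*}\cdot u_{k})-\sigma\|\leq\eta^{2}$ for all $k$. Let $\xi$ represent $\sigma$ in the positive cone of $\Hi$. Then $e'\xi=\xi$, so $u_{k}u_{k}'\xi$ is the vector of the cone that represents $\sigma(u_{k}^{*}\cdot u_{k})$. The squared distance between two vectors of the cone is at most the distance between their functionals \cite[Lemma 2.10]{Ha1}. This gives the third inequality.
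\end{proof}

\begin{lemma}\label{split}
Let $K\in\mathbb{N}$ and $0<\alpha\leq1$. Then there are a finite set $\Omega$ with $|\Omega|\geq K$, a unit vector $\xi\in\Hi$, and functions $w_{j}\colon\Omega\to\M$ and $r_{j},s_{j}\colon\Omega\to B(\Hi)$, for $1\leq j\leq K$, such that $\E\,r_{j}r_{j}^{*}\leq\alpha^{2}$ and, at every point of $\Omega$,
\[w_{j}=r_{j}+s_{j},\qquad\|w_{j}\|\leq1,\qquad\sum_{j=1}^{K}s_{j}^{*}s_{j}\leq1,\qquad\|w_{j}w_{j}'\xi-\xi\|\leq\alpha.\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{paradox} with $\eta=\alpha^{2}/(2K)$. By repeating terms, we may assume that $n\geq2$. Let $\Omega=\{1,\ldots,n\}^{K}$, $w_{j}(\omega)=u_{\omega_{j}}$ and $t_{j}(\omega)=h_{\omega_{j}}$. Define
\[z=1+\sum_{l=1}^{K}t_{l},\qquad z_{j}=z-t_{j},\qquad s_{j}=w_{j}t_{j}z_{j}^{-1},\qquad r_{j}=w_{j}-s_{j}.\]
The resolvent identity gives $t_{j}z_{j}^{-1}=(1+t_{j}z_{j}^{-1})t_{j}z^{-1}$, and $\|1+t_{j}z_{j}^{-1}\|\leq2$. Hence
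\[\sum_{j}s_{j}^{*}s_{j}\leq4z^{-1}\Big(\sum_{j}t_{j}^{2}\Big)z^{-1}\leq4(z-1)z^{-2}\leq1.\]
Next, $r_{j}=w_{j}(1-t_{j})+w_{j}t_{j}(1-z_{j}^{-1})$ and $(1-z_{j}^{-1})^{2}\leq z_{j}-1$. So
\[r_{j}r_{j}^{*}\leq2w_{j}(1-t_{j})w_{j}^{*}+2w_{j}t_{j}\Big(\sum_{l\neq j}t_{l}\Big)t_{j}w_{j}^{*}.\]
Averaging first over the coordinates other than $\omega_{j}$, we get $\E\,r_{j}r_{j}^{*}\leq2\eta+2(K-1)\eta=\alpha^{2}$.
\end{proof}

Below, $\Omega$ carries the uniform probability measure.

\begin{lemma}\label{signs}
Let $2<p<\infty$. Let $\Omega$ have $d$ elements and let $m\in\mathbb{N}$. Then there are $f_{1},\ldots,f_{m}\colon\Omega\to\{-1,1\}$ such that for every Hilbert space $\Hi_{0}$ and every $\zeta\in L^{2}(\Omega;\Hi_{0})$,
\[\sum_{i=1}^{m}\|\E f_{i}\zeta\|^{p}\leq C\Big(\|\zeta\|^{2}\max_{i}\|\E f_{i}\zeta\|^{p-2}+\frac{m}{d^{p/2}}\|\zeta\|^{p}\Big).\]
\end{lemma}
\begin{proof}
Choose the signs $f_{i}(\omega)$ independently and uniformly. For $1\leq k\leq m$, let $\lambda_{k}=d+k\log(em/k)$. We claim that with positive probability, for every $k$, every submatrix formed by $k$ rows of $(f_{i}(\omega))$ has norm at most $2\sqrt{10\lambda_{k}}$. The norm of such a submatrix is at most twice the maximum of its bilinear form over $\frac14$-nets of the real unit spheres, and these nets can be taken to have at most $9^{k}$ and $9^{d}$ points. By Hoeffding's inequality, the probability of failure is at most
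\[\sum_{k=1}^{m}(em/k)^{k}\,9^{k+d}e^{-5\lambda_{k}}\leq\sum_{k=1}^{\infty}e^{-k-d}<1.\]
Fix such signs. Let $\|\zeta\|=1$ and let $\beta_{1}\geq\ldots\geq\beta_{m}$ be the numbers $\|\E f_{i}\zeta\|$ in decreasing order. Then $k\beta_{k}^{2}\leq40\lambda_{k}/d$, and so
\[\beta_{k}^{2}\leq\min\Big(\beta_{1}^{2},\frac{40}{k}\Big)+\frac{40}{d}\log\frac{em}{k}.\]
Since $p>2$, comparison with integrals gives
\[\sum_{k=1}^{m}\min\Big(\beta_{1}^{2},\frac{40}{k}\Big)^{p/2}\leq C\beta_{1}^{p-2}\quad\text{and}\quad\sum_{k=1}^{m}\Big(\log\frac{em}{k}\Big)^{p/2}\leq Cm,\]
and the lemma follows.
\end{proof}

By an {\it $\M$-space} we mean a finite $l^{p}$ sum of Hilbert spaces, each of which is a finite multiple of $\Hi$. The algebra $\M$ acts diagonally and contractively on such a space.

\begin{lemma}\label{example}
Let $1<p<\infty$ and $p\neq2$. For every integer $K\geq32$, there are $\M$-spaces $\Y_{K}$ and $\Z_{K}$, a bounded operator $T\colon\Z_{K}\to\Y_{K}$ and a matrix $a$ over $\M$ such that the representation
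\[\phi_{K}(b)=\begin{pmatrix}b&Tb-bT\\0&b\end{pmatrix},\qquad b\in\M,\]
on $\X_{K}=(\Y_{K}\oplus\Z_{K})_{l^{p}}$ satisfies
\[\|\phi_{K}\|\leq C,\qquad\|a\|_{(p)}\leq C,\qquad\|\phi_{K}(a)\|_{p\to p}\geq\tfrac14K^{1/\max(p,p')}.\]
\end{lemma}
\begin{proof}
It suffices to treat $p>2$. Indeed, passing to $\phi_{K}^{\sharp}$ and $a^{*}$ gives the result for $p'$, with the two summands exchanged and $T$ replaced by $-T^{*}$.

Choose $0<\alpha\leq\frac18$ with $\alpha^{p-2}\leq1/K$, and apply Lemma \ref{split}. Let $d=|\Omega|$ and $m=\lceil d^{p/2}/K\rceil$, so that $1/K\leq md^{-p/2}\leq2/K$. Take $f_{1},\ldots,f_{m}$ from Lemma \ref{signs}. For $\zeta\in L^{2}(\Omega;\Hi)$, let
\[\Gamma\zeta=(\E f_{i}\zeta)_{1\leq i\leq m}\in l^{p}_{m}(\Hi).\]
Then
\begin{equation}\label{Gamma}
\|\Gamma\zeta\|^{p}\leq C\Big(\|\zeta\|^{2}\max_{i}\|\E f_{i}\zeta\|^{p-2}+\frac1K\|\zeta\|^{p}\Big),
\end{equation}
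and in particular $\|\Gamma\|\leq C$. Operator valued functions on $\Omega$ act pointwise on $L^{2}(\Omega;\Hi)$. By Lemma \ref{split} and the Cauchy-Schwarz inequality,
\begin{equation}\label{rs}
\|\E\,r_{j}\zeta\|\leq\alpha\|\zeta\|,\qquad\|r_{j}\zeta\|\leq2\|\zeta\|,\qquad\sum_{j}\|s_{j}\zeta\|^{2}\leq\|\zeta\|^{2}.
\end{equation}
The same inequalities hold for $r_{j}'$ and $s_{j}'$.

Let $\Z_{K}=L^{2}(\Omega;\Hi)$ and $\Y_{K}=l^{p}_{K}(l^{p}_{m}(\Hi))$. Define
\[T\zeta=K^{1/p}(\Gamma r_{j}'\zeta)_{1\leq j\leq K}.\]
Let $a$ be the matrix with rows indexed by the pairs $(j,i)$, columns indexed by $\Omega$, and entries
\[a_{(j,i),\omega}=d^{\frac1p-1}f_{i}(\omega)w_{j}(\omega).\]

We first estimate $\|\phi_{K}\|$. Let $b\in\M$ and $\zeta\in\Z_{K}$ have norm at most $1$. Since $w_{j}'$ commutes with $b$,
\[\zeta_{j}:=(r_{j}'b-br_{j}')\zeta=(bs_{j}'-s_{j}'b)\zeta.\]
By (\ref{rs}), the first expression gives $\|\E f_{i}\zeta_{j}\|\leq2\alpha$ for all $i$ and $j$, and the second gives $\sum_{j}\|\zeta_{j}\|^{2}\leq4$. As $\Gamma b=b\Gamma$, (\ref{Gamma}) yields
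\[\|(Tb-bT)\zeta\|^{p}=K\sum_{j}\|\Gamma\zeta_{j}\|^{p}\leq CK\Big(\alpha^{p-2}+\frac1K\Big)\sum_{j}\|\zeta_{j}\|^{2}\leq C.\]
Thus $\|\phi_{K}\|\leq C$.

Next we estimate $\|a\|_{(p)}$. Both (\ref{Gamma}) and (\ref{rs}) remain valid with $\Hi\otimes l^{2}$ in place of $\Hi$. For $\zeta\in L^{2}(\Omega;\Hi\otimes l^{2})$, they give $\|\Gamma r_{j}\zeta\|^{p}\leq C\|\zeta\|^{p}/K$ for each $j$, and $\sum_{j}\|\Gamma s_{j}\zeta\|^{p}\leq C\|\zeta\|^{p}$. Hence
\[\|a\zeta\|^{p}=d\sum_{j}\|\Gamma w_{j}\zeta\|^{p}\leq Cd\,\big(\E\|\zeta(\omega)\|^{2}\big)^{p/2}\leq C\sum_{\omega\in\Omega}\|\zeta(\omega)\|^{p}.\]
Thus $\|a\|_{(p)}\leq C$.

Finally, let $x=(x_{\omega})_{\omega\in\Omega}$, where $x_{\omega}=(0,d1_{\{\omega\}}\xi)\in\X_{K}$. Then $\|x\|^{p}=d\cdot d^{p/2}$. The $(j,i)$ entry of $\phi_{K}(a)x$ is an element of $\X_{K}$. Since $f_{i}^{2}=1$, the $(j,i)$ coordinate of its component in $\Y_{K}$ is
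\[(dK)^{1/p}\,\E(r_{j}'w_{j}-w_{j}r_{j}')\xi=(dK)^{1/p}\big(\E\,r_{j}'w_{j}\xi-\E\,w_{j}w_{j}'\xi+\E\,w_{j}s_{j}'\xi\big).\]
The first term in parentheses has norm at most $\alpha$, and the second has norm at least $1-\alpha$. Since $\sum_{j}\E\|s_{j}'\xi\|^{2}\leq1$, the third has norm at most $\frac14$ for all but at most $16$ values of $j$. So for at least $K/2$ values of $j$ and all $i$, the coordinate has norm at least $\frac12(dK)^{1/p}$. Therefore
\[\|\phi_{K}(a)x\|^{p}\geq\frac K2\cdot m\cdot\frac{dK}{2^{p}}\geq\frac{K}{2^{p+1}}\|x\|^{p}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i)$\Rightarrow$(ii). We may assume that $\A$ and the representation $\phi$ are unital. By Haagerup's theorem \cite[Theorem 3.1]{Ha2}, $\A$ has a virtual diagonal in the weak$^{*}$ closed convex hull of $\{a^{*}\otimes a:\|a\|\leq1\}$. By Mazur's theorem, there is therefore a net of finite sums $\Delta_{\iota}=\sum_{k}a_{\iota k}^{*}\otimes a_{\iota k}$, with $\sum_{k}\|a_{\iota k}\|^{2}\leq1$, such that
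\[\Big\|\sum_{k}a_{\iota k}^{*}a_{\iota k}-1\Big\|\to0\quad\text{and}\quad\|u^{*}\Delta_{\iota}u-\Delta_{\iota}\|_{\wedge}\to0\]
for every unitary $u$. Here $\|\cdot\|_{\wedge}$ is the projective tensor norm. Along an ultrafilter refining this net, define
\[N(x)=\lim_{\iota}\Big\|\Big(\sum_{k}|\phi(a_{\iota k})x|^{2}\Big)^{\frac12}\Big\|_{p}.\]
By (\ref{col}) and (\ref{row}), $N$ is an equivalent norm. By (\ref{gauss}), the renormed space embeds isometrically into an ultraproduct of $L^{p}$ spaces, which is an $L^{p}$ space \cite{He}.

For fixed $x$, define a linear map from the algebraic tensor product $\A\otimes\A$ into $L^{p/2}$ by $\Theta(b\otimes a)=\overline{\phi(b^{*})x}\,\phi(a)x$. The Cauchy-Schwarz inequality and (\ref{col}) give $\|\Theta(\Delta)\|_{p/2}\leq C\|\phi\|^{2}\|x\|^{2}\|\Delta\|_{\wedge}$. Hence
\[N(\phi(u)x)^{2}=\lim_{\iota}\|\Theta(u^{*}\Delta_{\iota}u)\|_{p/2}=\lim_{\iota}\|\Theta(\Delta_{\iota})\|_{p/2}=N(x)^{2}.\]
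The unit ball of $\A$ is the closed convex hull of the unitaries \cite{RD}, so $\phi$ is contractive for $N$.

(i)$\Rightarrow$(iii). Nuclear $C^{*}$-algebras are amenable \cite{Ha2}, and $B(L^{p})$ is a dual bimodule because $L^{p}$ is reflexive.

(iii)$\Rightarrow$(iv). With respect to the invariant subspace and any complement, write the representation as $\left(\begin{smallmatrix}\psi_{1}&\delta\\0&\psi_{2}\end{smallmatrix}\right)$. The off-diagonal part is a $(\psi_{1}\oplus\psi_{2})$-derivation. Taking the corner of an implementing operator, we get $\delta(a)=T\psi_{2}(a)-\psi_{1}(a)T$. The vectors $(Tz,z)$ form an invariant complement.

It remains to show that (ii) and (iv) both fail when $\A$ is not nuclear. In this case $\A^{**}$ is not injective \cite{Co1,CE}. It is a direct product of von Neumann algebras generated by cyclic $*$-representations, so $\M=\pi(\A)''$ is not injective for some cyclic $\pi$. Put $\M$ in standard form and apply Lemma \ref{example}. Let
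\[\X=(\oplus_{K\geq32}\X_{K})_{l^{p}},\qquad\Y=(\oplus_{K\geq32}\Y_{K})_{l^{p}},\qquad\phi=\oplus_{K\geq32}\phi_{K}.\]
Then $\phi$ is a unital representation of $\M$ on $\X$. On bounded sets, it is continuous for the strong operator topologies.

Suppose that $S$ is an isomorphism of $\X$ onto a subspace of an $L^{p}$ space and that $S\phi(\pi(\cdot))S^{-1}$ is contractive on $\A$. By Kaplansky's density theorem, $S\phi(\cdot)S^{-1}$ is contractive on $\M$. Lemma \ref{matrix} then gives
\[\|\phi_{K}(a)\|_{p\to p}\leq C\|S\|\|S^{-1}\|\|a\|_{(p)}\]
for all $K$ and all matrices $a$ over $\M$. This contradicts Lemma \ref{example} for large $K$. So $\phi\circ\pi$ is not similar to a contractive representation on a subspace of an $L^{p}$ space. It follows that $\Y$ has no invariant complement in $\X$. Otherwise $\phi\circ\pi$ would be similar to its diagonal part, which is a contractive representation on an $l^{p}$ sum of Hilbert spaces.

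Now embed $\X$ as a complemented subspace of an $L^{p}$ space, and extend $\phi\circ\pi$ by zero on a complement. The extension violates (ii), because a similarity would restrict to $\X$. It violates (iv), because an invariant complement of $\Y$ would meet $\X$ in an invariant complement of $\Y$ in $\X$. By the proof of (iii)$\Rightarrow$(iv), (iii) fails on the same space. If $\A$ is separable, then $\M$ has separable predual. So $\Hi$ and $\X$ are separable, and the space can be taken to be $L^{p}[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
We may assume that $\A$ and $\phi$ are unital.

(i) By convexity and \cite{RD}, we may assume that the $a_{i}$ are unitary. Let $y_{1},\ldots,y_{n}\in L^{p'}(\mu)$. Let $i_{1},\ldots,i_{L}$ be independent and uniformly distributed on $\{1,\ldots,n\}$. Put
\[w=a_{i_{1}}\cdots a_{i_{L}},\qquad b_{k}=a_{i_{1}}\cdots a_{i_{k-1}},\qquad c_{k}=a_{i_{k+1}}\cdots a_{i_{L}},\]
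and let $\xi_{k}=\phi(c_{k}^{*})x_{i_{k}}$ and $\eta_{k}=\phi^{\sharp}(b_{k})y_{i_{k}}$. Since $a_{i_{k}}=b_{k}^{*}wc_{k}^{*}$,
\[\sum_{i=1}^{n}\langle\phi(a_{i})x_{i},y_{i}\rangle=\frac nL\,\E\sum_{k=1}^{L}\langle\phi(w)\xi_{k},\eta_{k}\rangle.\]
The operator $\phi(w)$ does not depend on $k$. By (\ref{gauss}) and H\"older's inequality, the modulus of this sum is at most
\begin{equation}\label{two}
\|\phi\|\left(\E\int\Big(\frac nL\sum_{k}|\xi_{k}|^{2}\Big)^{p/2}d\mu\right)^{\frac1p}\left(\E\int\Big(\frac nL\sum_{k}|\eta_{k}|^{2}\Big)^{p'/2}d\mu\right)^{\frac1{p'}}.
\end{equation}
We use the following inequality \cite[Section 20]{Bu}. If $(Z_{k})$ is nonnegative and adapted to a filtration $(\mathcal{F}_{k})$, then
\[\E\Big(\sum_{k}Z_{k}\Big)^{q}\leq C_{q}\,\E\Big(\sum_{k}\E(Z_{k}|\mathcal{F}_{k-1})\Big)^{q}+C_{q}\sum_{k}\E Z_{k}^{q},\]
and the last sum can be omitted when $0<q\leq1$. Apply this pointwise with $q=p'/2$, $Z_{k}=\frac nL|\eta_{k}|^{2}$ and $\mathcal{F}_{k}$ generated by $i_{1},\ldots,i_{k}$. We have
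\[\sum_{k}\E(Z_{k}|\mathcal{F}_{k-1})=\sum_{k=1}^{L}\sum_{i=1}^{n}|\phi^{\sharp}(L^{-1/2}b_{k})y_{i}|^{2},\]
to which (\ref{col}) applies. If $q>1$, then $\sum_{k}\E\int Z_{k}^{q}\,d\mu=O(L^{1-q})$ tends to $0$ as $L\to\infty$. So the limit superior of the last factor in (\ref{two}) is at most $C\|\phi\|\|(\sum_{i}|y_{i}|^{2})^{1/2}\|_{p'}$. Revealing the indices in the reverse order, we get the bound $C\|\phi\|\|(\sum_{i}|x_{i}|^{2})^{1/2}\|_{p}$ for the other factor. Now (i) follows by duality.

(ii) This is the usual change of density argument; compare \cite{JJ,KL}. The case $p=2$ is trivial. Suppose that $p>2$. Let $R=C\|\phi\|^{3}$ be the constant in (i), and let $\mathcal{W}$ be the positive part of the unit ball of $L^{(p/2)'}(\mu)$, which is weakly compact and convex. For $v_{0}\in\mathcal{W}$, (i) gives
\[\sum_{i}\int|\phi(a_{i})x_{i}|^{2}v_{0}\,d\mu\leq R^{2}\max_{v_{1}\in\mathcal{W}}\sum_{i}\int|x_{i}|^{2}v_{1}\,d\mu\]
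for all finite families with $\|a_{i}\|\leq1$. By the minimax theorem, one $v_{1}\in\mathcal{W}$ works for all families. Start with a strictly positive $v_{0}$, and iterate to obtain $v_{1},v_{2},\ldots$. Then $v=\sum_{k}2^{-k}v_{k}$ satisfies the required inequality with constant $2R^{2}$. If $p<2$, apply this to $\phi^{\sharp}$. By duality, the reciprocal of the resulting weight works for $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Again we may assume that $\A$ and $\phi$ are unital. By \cite[Theorem 2.1(i)]{Bo}, the set $\{\phi(a)x:\|a\|\leq1\}$ is relatively norm compact for every $x\in l^{p}$. So the strong closure $G$ of $\{\phi(u):u\text{ unitary}\}$ is a compact group. Give $G$ its Haar probability measure, and let $\rho$ be the right regular representation on $L^{2}(G)$. Define $V_{j}\colon l^{p}\to L^{2}(G)$ and $U_{j}\colon l^{p'}\to L^{2}(G)$ by
\[(V_{j}x)(g)=(gx)(j),\qquad(U_{j}y)(g)=((g^{-1})^{*}y)(j).\]
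Haar measure is a weak$^{*}$ limit of finitely supported probability measures on $\{\phi(u):u\text{ unitary}\}$. So (\ref{col}), applied to $\phi$ and $\phi^{\sharp}$, shows that
\[V=(V_{j})\colon l^{p}\to l^{p}(L^{2}(G))\quad\text{and}\quad U=(U_{j})\colon l^{p'}\to l^{p'}(L^{2}(G))\]
are bounded. We have $U^{*}V=I$, $Vg=\rho(g)V$ and $U^{*}\rho(g)=gU^{*}$ for $g\in G$.

By Pitt's theorem, $V_{j}$ is compact if $p>2$, and $U_{j}$ is compact if $p<2$. By the Peter-Weyl theorem, there are finite rank orthogonal projections $E_{j}$ commuting with $\rho$ such that $\|U_{j}^{*}(1-E_{j})V_{j}\|\leq2^{-j-1}$. Let $E=\oplus_{j}E_{j}$. Then $\|U^{*}EV-I\|\leq\frac12$, so $U^{*}EV$ is invertible, and it commutes with $\phi(\A)$.

Let $\Hi_{j}$ be the range of $E_{j}V_{j}$. The kernel of $E_{j}V_{j}$ is invariant under $G$, and hence under $\phi(\A)$. So $\pi_{j}(a)E_{j}V_{j}x=E_{j}V_{j}\phi(a)x$ defines a unital representation on $\Hi_{j}$. It sends unitaries to unitaries, so it is a $*$-representation. The operator $EV\colon l^{p}\to(\oplus_{j}\Hi_{j})_{l^{p}}$ intertwines $\phi$ with $\oplus_{j}\pi_{j}$, and it has the intertwining left inverse $(U^{*}EV)^{-1}U^{*}$. The range of $EV$ is the required subspace, and the kernel of this left inverse is an invariant complement.
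\end{proof}

\end{document}
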